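\documentclass[a4paper,10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\Cv}{\mathcal{C}}
\newcommand{\sy}{\mathfrak{sp}}

\title{Generic ellipticity and the mean index on convex energy surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ekeland's conjecture states that every compact convex hypersurface in $\R^{2n}$ carries an elliptic closed characteristic. We prove that, for every odd $n$, it holds on an open and dense set of hypersurfaces in the $C^2$ topology. No symmetry, pinching or finiteness is assumed. For even $n$ we obtain a closed characteristic with at most $2\log_2 n$ Floquet multipliers off the unit circle, and with at most two if $24\nmid n$. On a generic hypersurface these orbits determine the mean indices of the non-periodic orbits. The mean index set is a non-degenerate interval, their mean indices are dense in it, and a residual set of orbits has the whole of it as mean index interval.
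\end{abstract}

\section{Introduction}

We study the periodic and non-periodic orbits of the Hamiltonian system
\begin{equation}\label{eq:system}
\dot x=JH'(x),\qquad H(x)=1,
\end{equation}
in $\R^{2n}$, $n\ge2$. Here $J$ is the standard symplectic matrix, and we write $\omega(u,v)=\langle Ju,v\rangle$. Our standing assumption is
\begin{itemize}
\item[{\bf(H1)}] $H\in\St:=\{H\in C^2(\R^{2n}\setminus\{0\},(0,\infty))\mid H(sx)=s^2H(x)\text{ for }s>0\}$.
\end{itemize}
We give $\St$ the topology of $C^2(S^{2n-1})$. The sets $\Sigma=H^{-1}(1)$ are the compact strictly star-shaped $C^2$ hypersurfaces. The strictly convex ones correspond to the open subset $\Cv=\{H\in\St\mid H''>0\}$.

Let $\phi^t$ be the flow and $\Phi^t_x=D\phi^t(x)$. By homogeneity, $x(t)$ and $\dot x(t)$ both solve the linearized equation. The symplectic complements $\xi_x$ of the planes $\mathrm{span}\{x,JH'(x)\}$ therefore form an invariant bundle $\xi$ over $\Sigma$. A \emph{closed characteristic} is a periodic orbit $x$ of \eqref{eq:system}, taken with its minimal period $\tau$. Its Floquet multipliers are $1,1$ and the eigenvalues of its monodromy $\Phi^\tau|_\xi$. It is \emph{elliptic} if all of them lie on the unit circle $\U$.

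\begin{defn}
A closed characteristic has \emph{type $k$} if exactly $2k$ eigenvalues of its monodromy, counted with multiplicity, lie outside $\U$, and the others are simple.
\end{defn}

Such an orbit persists, with the same type, under small changes of $H$. Type $0$ implies elliptic, and type $n-1$ means hyperbolic.

A basic stability problem, known as Ekeland's conjecture \cite{Eke90}, asks whether every $H\in\Cv$ has an elliptic closed characteristic. Ekeland \cite{Eke86} proved this under a pinching condition. Dell'Antonio, D'Onofrio and Ekeland \cite{DDE92} proved it for $\Sigma=-\Sigma$, and Abreu and Macarini \cite{AM17} extended their result to dynamically convex Reeb flows with symmetry. Long and Zhu \cite{LZ02} proved it when there are finitely many closed characteristics; see \cite{HO17,LLW25,LO26} for later work under that assumption. To our knowledge, no result free of assumptions of these kinds was available for $n\ge3$, even for generic hypersurfaces. Our main result is the following.

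\begin{thm}\label{thm:odd}
Let $n$ be odd or $n=2$. The set of $H$ having a closed characteristic of type $0$ is open and dense in $\St$. In particular, Ekeland's conjecture holds on an open and dense subset of $\Cv$.
\end{thm}

The parity of $n$ enters through vector fields on spheres. For $n\ge3$, let $\kappa(n)$ be the largest number of everywhere $\C$-linearly independent sections of the bundle $(\C x)^\perp$ over $S^{2n-1}\subset\C^n$. Put $\kappa(2)=0$. By the theorem of Atiyah--Todd and Adams--Walker, recalled in Section \ref{sec:appendix},
\begin{equation}\label{eq:kappa}
\kappa(n)=0\ \text{ for odd }n,\qquad \kappa(n)\le1\ \text{ if }24\nmid n,\qquad \kappa(n)\le\log_2n\ \text{ for all }n.
\end{equation}

\begin{thm}\label{thm:all}
For every $n\ge2$, the set of $H$ having a closed characteristic of type at most $\kappa(n)$ is open and dense in $\St$.
\end{thm}

The closed characteristics that we find are long, and they can be made to follow the non-periodic orbits. For an arbitrary orbit, Hu and Wu \cite{HW20} introduced the \emph{mean index interval}
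\[
\I(x)=\Big[\varliminf_{T\to+\infty}\frac{i_1(\Phi_x,[0,T])}{T},\ \varlimsup_{T\to+\infty}\frac{i_1(\Phi_x,[0,T])}{T}\Big],
\qquad \I(\Sigma)=\bigcup_{x\in\Sigma}\I(x),
\]
where $i_1$ is the Maslov-type index. It is a point for periodic orbits, for almost every orbit \cite{Eke90}, and for quasi-periodic orbits \cite{HW20}. We describe it on a generic hypersurface. Let $\mu_y$ denote the invariant probability measure on a closed characteristic $y$.

\begin{thm}\label{thm:index}
There is a residual set $\mathcal R\subset\St$ such that, for each $H\in\mathcal R$, the following hold with some $k\le\kappa(n)$.
\begin{itemize}
\item[(i)] For every invariant probability measure $\mu$ on $\Sigma$ there are closed characteristics $y_i$ of type $k$ such that $\mu_{y_i}\to\mu$ weakly and $y_i(\R)\to\Sigma$ in the Hausdorff distance.
\item[(ii)] $\I(\Sigma)$ is a compact interval of positive length. It is the closure of the set of mean indices of the closed characteristics of type $k$.
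\item[(iii)] $\I(x)=\I(\Sigma)$ for a residual set of $x\in\Sigma$.
\end{itemize}
\end{thm}

Thus for odd $n$ and generic $H$, each number in the mean index interval of each orbit is a limit of mean indices of elliptic closed characteristics.

For asymptotically periodic systems, Hu and Wu relate the mean index to the Fredholm property, that is, to exponential dichotomy. Ellipticity is governed by a weaker property, the existence of a dominated splitting (Definition \ref{def:dom}). Our proof shows that this is the only obstruction.

\begin{cor}\label{cor:even}
For every $n\ge2$, Ekeland's conjecture holds on a dense subset of $\Cv$ if and only if there is no $H\in\Cv$ for which $\xi$ has a dominated splitting.
\end{cor}

We do not know whether such an $H$ exists for even $n\ge4$, so in those dimensions Theorem \ref{thm:all} falls short of ellipticity. We also make no claim about every hypersurface, or about topologies finer than $C^2$.

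The alternative between elliptic points and domination is known for generic symplectic diffeomorphisms. It is due to Newhouse \cite{New77}, Arnaud \cite{Arn02}, Saghin and Xia \cite{SX06}, and Horita and Tahzibi \cite{HT06}. Bessa and Lopes Dias \cite{BD09} proved a version for Hamiltonian flows with two degrees of freedom, and the case $n=2$ of Theorem \ref{thm:odd} should be regarded as known. We prove the version needed here, with control of the invariant measure, by methods that go back to Ma\~n\'e \cite{Man82}, Bonatti, D\'iaz and Pujals \cite{BDP03}, and Bochi and Viana \cite{BV05}. The approximation of measures follows \cite{ABC11}. It is also known that topology can forbid partial hyperbolicity; see \cite{Boc10}. The additional step here is Theorem \ref{thm:bound}, which bounds the dominated part by $\kappa(n)$ on every star-shaped hypersurface.

Section \ref{sec:dom} proves this bound. Section \ref{sec:linear} treats the linear system along a long closed orbit. We construct the elliptic orbits in Section \ref{sec:elliptic} and study the mean index in Section \ref{sec:index}. Section \ref{sec:appendix} is an appendix which states the results that we quote.

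\section{The dominated splittings of the linearized flow}\label{sec:dom}

\begin{defn}\label{def:dom}
Let $E\subset\xi$ be a continuous invariant subbundle. An invariant splitting $E=U\oplus W$ with $0<\dim U=k<\dim E$ is \emph{dominated of index $k$} if there is $N>0$ such that
\begin{equation}\label{eq:dom}
|\Phi^N_xw|\le\tfrac12|\Phi^N_xu|
\end{equation}
for all $x\in\Sigma$ and all unit vectors $u\in U_x$, $w\in W_x$.
\end{defn}

We use the following standard facts \cite[Appendix B]{BDV05}, \cite{BG09}. A splitting of given index which satisfies \eqref{eq:dom} along a whole orbit is unique. Dominated splittings are continuous, they are nested, and they persist under $C^1$-small changes of the vector field. One of index $k$ exists if and only if the singular values $\sigma_1\ge\sigma_2\ge\cdots$ of $\Phi^t_x|_E$ satisfy $\sigma_{k+1}/\sigma_k\le Ce^{-at}$ for some $C,a>0$ and all $x\in\Sigma$, $t\ge0$.

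Let $k(H)$ be the largest index $k\le n-1$ of a dominated splitting of $\xi$. Put $k(H)=0$ if there is none.

\begin{lem}\label{lem:split}
There is a continuous invariant splitting $\xi=E^u\oplus E^c\oplus E^s$ with the following properties. The bundles $E^u$ and $E^s$ are isotropic of rank $k(H)$, and they are uniformly expanded and contracted respectively. The bundle $E^c$ is the symplectic complement of $E^u\oplus E^s$ in $\xi$, and it has no dominated splitting.
\end{lem}

\begin{proof}
Use a metric on $\xi$ compatible with $\omega$, so that $\sigma_j\sigma_{2n-1-j}=1$. Then $j$ is a dominated index if and only if $2n-2-j$ is. If $k=k(H)=0$, take $E^c=\xi$.

Otherwise the splittings of indices $k$ and $2n-2-k$ give three bundles. The singular values of $\Phi^t$ on them are comparable to the corresponding $\sigma_j$. Since $\sigma_k\sigma_{k+1}\ge1$, we have $\sigma_k^2\ge\sigma_k/\sigma_{k+1}$, which gives the expansion and contraction. For unit vectors $v\in E^s$ and $w\in E^c\oplus E^s$,
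\[
|\omega(v,w)|\le|\Phi^tv|\,|\Phi^tw|\le C\sigma_{k+1}/\sigma_k\longrightarrow0.
\]
Reversing time gives $\omega(E^u,E^u\oplus E^c)=0$. A dominated splitting of $E^c$ would contradict the maximality of $k$.
\end{proof}

\begin{lem}\label{lem:anosov}
For every $H\in\St$ we have $E^c\ne0$.
\end{lem}

\begin{proof}
Suppose $E^c=0$. This condition is open, so we may assume that $H$ is smooth. All closed orbits are then non-degenerate, and $L_x=\R x\oplus E^u_x$ is an invariant field of Lagrangian subspaces. Since $\Sigma$ is simply connected, the map $\det^2L:\Sigma\to\U$ has a continuous argument. By \eqref{eq:compare}, $i_1(\Phi_x,[0,T])$ is bounded independently of $x$ and $T$. But a non-degenerate star-shaped hypersurface has closed orbits, possibly iterated, of arbitrarily large index \cite[Theorem 1.1]{GH18}.
\end{proof}

The next lemma is Steenrod's argument for plane fields on spheres \cite[\S27]{Ste51}.

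\begin{lem}\label{lem:sum}
Let $F_1,\dots,F_l$ be vector bundles over $S^m$, $m\ge2$, all real or all complex, of ranks $r_1,\dots,r_l$. Then $F_1\oplus\cdots\oplus F_l$ has $\sum_jr_j-\max_jr_j$ everywhere independent sections.
\end{lem}

\begin{proof}
Write $r=\sum_j r_j$. The clutching map of the sum is the pointwise product of $l$ maps into $SO(r)$, or $U(r)$. The $j$th factor is the identity outside the $j$th diagonal block. The group is connected, so conjugating a factor by a constant does not change its homotopy class. We may therefore move each block to the upper left corner. The product then fixes the last $r-\max_jr_j$ basis vectors.
\end{proof}

\begin{thm}\label{thm:bound}
For every $H\in\St$ we have $k(H)\le\kappa(n)$.
\end{thm}

\begin{proof}
Put $k=k(H)$ and $c=n-1-k$. Lemma \ref{lem:anosov} gives $c\ge1$, which settles $n=2$. Let $n\ge3$. Deforming $H$ to $|x|^2$ identifies $\xi$, as a symplectic bundle, with $(\C x)^\perp$ over $S^{2n-1}$. Compatible complex structures are unique up to homotopy. Hence $(\C x)^\perp$ is the sum of the complex bundles $E^u\otimes\C$ and $E^c$, of complex ranks $k$ and $c$.

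If $k\le c$, Lemma \ref{lem:sum} gives $k$ independent sections of $(\C x)^\perp$. So $k\le\kappa(n)$.

Suppose $k>c$. Then $k\le n-2$ and $2c\le n-2$. Apply Lemma \ref{lem:sum} to the real splitting
\[
T\Sigma=E^u\oplus E^s\oplus E^c\oplus\R JH'.
\]
It gives at least $(2n-1)-(n-2)=n+1$ independent vector fields on $S^{2n-1}$. By Theorem \ref{thm:spheres}(i), this forces $n=4$, and so $k=2$, $c=1$. Now $E^u$ and $E^c$ are real plane bundles over $S^7$, hence trivial. Then $(\C x)^\perp$ is trivial, which contradicts $\kappa(4)=1$.
\end{proof}

\section{The linear system along a long closed orbit}\label{sec:linear}

In this section $H$ is fixed and $\dim E^c=2c$. Choose a continuous compatible complex structure $J^c$ on $E^c$. All norms refer to the associated metric, and all maps are restricted to $E^c$. Let $K\ge1$ bound $\|\Phi^t_x\|$ for $|t|\le1$.

A \emph{control} along an orbit $x$ is a piecewise continuous family $Y(t)\in\sy(E^c_{x(t)})$, with norm $\|Y\|=\sup_t\|Y(t)\|$. We extend $Y(t)$ by zero on the symplectic complement of $E^c$ in $\R^{2n}$. Let $\Phi_Y^t$ be the fundamental solution of
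\begin{equation}\label{eq:control}
\dot z=\big(JH''(x(t))+Y(t)\big)z .
\end{equation}
It preserves $E^c$ and agrees with $\Phi^t$ on the complement.

If $v\neq0$ and $z$ lie in a fibre of $E^c$, take $w=\pm J^cv/|v|^2$ with $\omega(w,v)=1$. Then
\[
Y=\omega(w,\cdot)z+\omega(z,\cdot)w-\omega(z,v)\,\omega(w,\cdot)w
\]
is infinitesimally symplectic and $Yv=z$. So a nowhere zero, piecewise $C^1$ curve $\Phi^tq(t)$ in $E^c$ solves \eqref{eq:control} for a control with
\begin{equation}\label{eq:cost}
\|Y(t)\|\le3\,|\Phi^t\dot q(t)|\,/\,|\Phi^tq(t)|.
\end{equation}

\begin{lem}\label{lem:steer}
Let $x_i$ be closed characteristics with periods $\tau_i$ and $x_i(\R)\to\Sigma$. Let $\epsilon>0$. For all large $i$ the following holds. If $U,W\subset E^c_{x_i(0)}$ are non-zero subspaces with $\dim U+\dim W=2c$, then there is a control on $[0,3\tau_i]$ with
\[
\|Y\|<\epsilon,\qquad \Phi_Y^{3\tau_i}U\cap\Phi^{3\tau_i}W\ne0 .
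\]
\end{lem}

\begin{proof}
Choose $\alpha\in(0,1/2)$, $\beta>0$ and $N>1$, in this order, such that
\[
6K^2\alpha<\epsilon,\qquad 6K^2\beta/\alpha<\epsilon,\qquad \beta e^{\beta(N-1)}\ge4/\alpha .
\]
Suppose that the conclusion fails for some $i$, $U$ and $W$. Put $U_t=\Phi^tU$ and $W_t=\Phi^tW$.

Step 1. Suppose that, at some time, two unit vectors $v,w$ satisfy $|v-w|\le\alpha$. Apply \eqref{eq:cost} to $q(s)=(1-s)v+sw$. It shows that a control of norm less than $\epsilon$ takes $v$ to $\Phi^1w$ in unit time. Hence, for $0\le t\le3\tau_i-1$, the unit spheres of $U_t$ and $W_t$ are more than $\alpha$ apart. It follows that
\begin{equation}\label{eq:angle}
|u+w|\ge\tfrac\alpha2\max\{|u|,|w|\},\qquad u\in U_t,\ w\in W_t .
\end{equation}

Step 2. We show that $U_t,W_t$ satisfy \eqref{eq:dom} for $0\le t\le3\tau_i-N-1$. If not, there are unit vectors $u\in U_t$, $w\in W_t$ with $|\Phi^Nw|>\frac12|\Phi^Nu|$. Put $q(s)=u+\psi(s)w$, where $\psi(s)=\beta s$ on $[0,1]$ and $\psi(s)=\beta e^{\beta(s-1)}$ on $[1,N]$. By \eqref{eq:cost} and \eqref{eq:angle}, the curve $\Phi^sq(s)$ needs a control of norm at most $6K^2\beta/\alpha$. At time $N$ its direction differs from that of $\Phi^Nw$ by at most
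\[
\frac{2|\Phi^Nu|}{\psi(N)|\Phi^Nw|}\le\frac4{\psi(N)}\le\alpha .
\]
By Step 1, one more unit of time brings it into $W_{t+N+1}$. This is a contradiction.

Step 3. Suppose that the conclusion fails for infinitely many $i$. We may assume that $\dim U$ does not depend on $i$. Note that $\tau_i\to\infty$. Given $p\in\Sigma$, choose $t_i\in[\tau_i,2\tau_i]$ with $x_i(t_i)\to p$, and take a limit of the pairs $(U_{t_i},W_{t_i})$ along a subsequence. By Steps 1 and 2, it is a splitting of $E^c_p$ which satisfies \eqref{eq:dom} along the whole orbit of $p$. By uniqueness these splittings form a dominated splitting of $E^c$. This contradicts Lemma \ref{lem:split}.
\end{proof}

Let $T$ be a multiple of the period of a closed characteristic, and let $Y$ be a $T$-periodic control along it. Its \emph{exponents} $\lambda_1(Y)\ge\dots\ge\lambda_{2c}(Y)$ are the numbers $T^{-1}\log|\zeta|$, where $\zeta$ runs over the eigenvalues of $\Phi^T_Y$ on $E^c$. Put $\Lambda_j=\lambda_1+\dots+\lambda_j\ge0$.

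\begin{lem}\label{lem:lower}
Let $x$ be a closed characteristic of period $\tau$ which satisfies the conclusion of Lemma \ref{lem:steer}. Then there are a multiple $T$ of $\tau$ and a $T$-periodic control with $\|Y\|<\epsilon$ and $\lambda_1(Y)<\epsilon$.
\end{lem}

\begin{proof}
Let $\mathcal Y$ be the set of controls of norm less than $\epsilon$ which have a period in $\tau\Z$ and vanish on an interval $(a\tau,(a+3)\tau)$, $a\in\Z$. Put $F=\sum_j\Lambda_j$, and choose $Y\in\mathcal Y$ with
\[
F(Y)<\inf_{\mathcal Y}F+\frac{\epsilon}{4c}.
\]
We may assume that $a=0$ and that the period is $T\ge3\tau$. Put $M=\Phi_Y^T$.

Suppose that $g=\lambda_j(Y)-\lambda_{j+1}(Y)>0$. Let $U$ be the spectral subspace of $M$ for the first $j$ exponents, and $W$ the one for the others. Change $Y$ on $[0,3\tau]$ by Lemma \ref{lem:steer}. This gives a control on $[0,T]$ whose solution $M'$ at time $T$ satisfies $M'U\cap W\neq0$. Let $Y_l\in\mathcal Y$ be the control whose period consists of $l$ periods of $Y$, the changed period, and $l$ more periods of $Y$. Its monodromy is $M^lM'M^l$.

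Write $\wedge^jE^c=\wedge^jU\oplus G$, where $G$ is the kernel of $\wedge^j\pi$ and $\pi$ is the projection to $U$ along $W$. Both summands are invariant under $\wedge^jM$. The spectral radii on them are $e^{T\Lambda_j(Y)}$ and $e^{T(\Lambda_j(Y)-g)}$. Since $\pi M'|_U$ is singular, $\wedge^jM'$ maps $\wedge^jU$ into $G$. Therefore
\[
\log\|\wedge^j(M^lM'M^l)\|\le lT\big(2\Lambda_j(Y)-g\big)+o(l).
\]
So $\Lambda_j(Y_l)\le\Lambda_j(Y)-g/2+o(1)$ as $l\to\infty$. For the other indices $j'$, submultiplicativity gives $\Lambda_{j'}(Y_l)\le\Lambda_{j'}(Y)+o(1)$. By the choice of $Y$, we get $g<\epsilon/(2c)$.

This holds for every $j$, and $\lambda_{2c}=-\lambda_1$. Hence $\lambda_1(Y)<\epsilon$.
\end{proof}

\begin{lem}\label{lem:unit}
Let $Y$ be a $T$-periodic control with $\lambda_1(Y)<\delta$. Then there is a continuous $T$-periodic control $Y'$ with $\|Y'\|<\|Y\|+\delta$, such that the eigenvalues of $\Phi^T_{Y'}$ on $E^c$ are simple and lie on $\U$.
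\end{lem}

\begin{proof}
Let $U_t$ be the unstable subspace of $\Phi_Y$ in $E^c_{x(t)}$. It is isotropic and $T$-periodic. Suppose it is non-zero, and let $s$ be the least positive exponent. Let $X(t)\in\sy(E^c)$ equal $I$ on $U_t$, $-I$ on $J^cU_t$, and $0$ on their orthogonal complement.

The control $Y-sX$ preserves $U_t$ and its symplectic orthogonal $U_t^\omega$. It lowers the exponents on $U_t$ by $s$. It does not change the flow on $U_t^\omega/U_t$, and the flow on $E^c/U_t^\omega$ is dual to the one on $U_t$. So the unstable dimension drops. After at most $c$ such steps, of total size $\lambda_1(Y)$, the monodromy $M$ has its spectrum on $\U$.

Next we approximate $M$ by matrices with simple spectrum on $\U$. Write $M=M_0e^Z$, with $M_0$ semisimple and $Z$ nilpotent, commuting with each other. If $Z\ne0$, the Jacobson--Morozov theorem puts $Z$ in an $\mathfrak{sl}_2$-triple $(Z,Z^0,Z^-)$ in the centralizer of $M_0$, which is reductive. For $a>0$, the element $Z-aZ^-$ is semisimple with imaginary spectrum. So $M_0e^{Z-aZ^-}$ generates a relatively compact group. In all cases $M$ is a limit of symplectic conjugates of elements of $U(c)$. The elements of $U(c)$ with $2c$ distinct eigenvalues on $\R^{2c}$ are dense in $U(c)$, so the approximation follows.

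A monodromy $Me^A$ with $A$ small is obtained by adding the small control
\begin{equation}\label{eq:realize}
\psi(t)\,\Phi_Y^tA(\Phi_Y^t)^{-1},\qquad \psi\in C_c^\infty(0,T),\quad \int\psi=1,
\end{equation}
where $Y$ is the control reached so far. Finally, multiply the control by a cut-off function which vanishes near its jumps. This does not increase the norm and changes the monodromy arbitrarily little. Simple spectrum on $\U$ is an open condition, so the lemma follows.
\end{proof}

\section{The existence of elliptic closed characteristics}\label{sec:elliptic}

We identify different hypersurfaces by radial projection. If $g$ is $C^2$-small and supported near $\Sigma$, then $\{H+g=1\}$ is the level $1$ of a unique $H_g\in\St$, which is close to $H$. The flows of $H+g$ and $H_g$ on this level differ by a time change close to the identity. They have the same closed orbits and the same multipliers.

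We need the following form of Franks' lemma. The constant does not depend on the length of the orbit.

\begin{lem}\label{lem:franks}
Let $y$ be a closed characteristic of period $\tau$. Let $Y(t)\in\sy(\xi_{y(t)})$ be continuous and $\tau$-periodic, extended by zero on $\mathrm{span}\{y,\dot y\}$. Then there is $g\in C^2$, supported in a given neighborhood of $y$, such that
\[
g(y(t))=0,\quad g'(y(t))=0,\quad Jg''(y(t))=Y(t),\qquad \|g\|_{C^2}\le C_n\|Y\|.
\]
Here $\|Y\|$ is taken in the Euclidean norm. If $H$ and $Y$ are smooth, $g$ can be taken smooth.
\end{lem}

\begin{proof}
The matrix $S=-JY$ is symmetric and $S\dot y=0$. Since $y$ is an embedded $C^1$ curve, $S(p)(q-p)=o(|q-p|)$ uniformly for $p,q$ on it. So $(0,0,S)$ satisfies the hypothesis of Whitney's extension theorem, and it is the $2$-jet of some $g_0\in C^2$. In the smooth case, take instead $g_0(y(t)+z)=\frac12\langle S(t)z,z\rangle$ for small $z\perp\dot y(t)$.

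Assume $Y\ne0$. For small $r$, on the $3r$-neighborhood of $y$ we have
\[
\|g_0''\|\le2\|Y\|,\qquad |g_0'|\le6r\|Y\|,\qquad |g_0|\le9r^2\|Y\|.
\]
Let $\chi$ be the indicator function of the $2r$-neighborhood, mollified at scale $r$. It equals $1$ near $y$, and its $j$th derivatives are $O(r^{-j})$ with constants depending only on $n$ and $j$. Take $g=\chi g_0$.
\end{proof}

Call a sequence of hyperbolic closed characteristics $x_i$ \emph{admissible} if each has a transverse homoclinic orbit and $x_i(\R)\to\Sigma$.

\begin{thm}\label{thm:perturb}
Suppose that $H\in\St$ has an admissible sequence with $\mu_{x_i}\to\mu$. Then there are $H_i\to H$ and closed characteristics $y_i$ of $H_i$, of type $k(H)$, such that $\mu_{y_i}\to\mu$ and $y_i(\R)\to\Sigma$.
\end{thm}

\begin{proof}
Fix $\epsilon>0$. Take $x=x_i$ with $i$ large, and let $\tau$ be its period. Let $Y$ and $T$ be given by Lemma \ref{lem:lower}. This control runs several times around $x$, so we first move it to an orbit which is traversed only once.

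Step 1. Replacing $T$ by a multiple, we may assume
\begin{equation}\label{eq:block}
K^{\tau+2}\,\|\Phi^T_Y|_{E^c}\|<e^{\epsilon T}.
\end{equation}
By continuity, $x(0)$ has a neighborhood $O$ in $\Sigma$ such that each orbit segment of length $T$ starting in $O$ carries a control of norm less than $\epsilon$ satisfying \eqref{eq:block}.

By Theorem \ref{thm:homoclinic}(i), there are closed characteristics $y$ which follow the homoclinic orbit once and then make arbitrarily many turns near $x$. Let $\tau_y$ be the minimal period of $y$. Outside a time interval of bounded length, $y$ meets $O$ in every time interval of length $\tau+1$. So, apart from a bounded time, one period of $y$ consists of segments of length $T$ starting in $O$, separated by gaps of length at most $\tau+1$.

Put the above controls on these segments, and the zero control elsewhere. By \eqref{eq:block}, the monodromy on $E^c$ has norm at most $Ce^{\epsilon\tau_y}$, with $C$ independent of the number of turns. When that number is large, we have a $\tau_y$-periodic control of norm less than $\epsilon$ with $\lambda_1<2\epsilon$. Moreover $\mu_y$ is close to $\mu_x$, and $y$ passes close to every point of $x$.

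Step 2. Lemma \ref{lem:unit} gives a continuous $\tau_y$-periodic control of norm less than $3\epsilon$ whose monodromy on $E^c$ has simple spectrum on $\U$. On $E^u\oplus E^s$ the monodromy is unchanged, and hyperbolic. Realize this control by Lemma \ref{lem:franks}. Then $y$ is a closed characteristic of $H_g$ of type $k(H)$, and $\|g\|_{C^2}\le C'\epsilon$ with $C'$ depending only on $H$. Let $\epsilon\to0$ and $i\to\infty$.
\end{proof}

{\bf Proof of Theorems \ref{thm:odd} and \ref{thm:all}.}
\begin{proof}
Openness follows from the persistence of orbits of a given type. By Theorem \ref{thm:connect}(i) and Theorem \ref{thm:homoclinic}(ii), a dense set of $H\in\St$ has an admissible sequence. After passing to a subsequence, its measures converge. By Theorem \ref{thm:perturb}, such an $H$ is a limit of Hamiltonians with a closed characteristic of type $k(H)$. Theorem \ref{thm:bound} gives $k(H)\le\kappa(n)$, which proves Theorem \ref{thm:all}. Theorem \ref{thm:odd} is the case $\kappa(n)=0$.
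\end{proof}

{\bf Proof of Corollary \ref{cor:even}.}
\begin{proof}
If $k(H)=0$ on all of $\Cv$, the preceding proof gives density. If $k(H)\ge1$ for some $H\in\Cv$, the same holds in a neighborhood of $H$. By Lemma \ref{lem:split}, no Hamiltonian in that neighborhood has an elliptic closed characteristic.
\end{proof}

\section{The mean index of non-periodic orbits}\label{sec:index}

We first express the mean index through invariant measures. The function $r_T$ is defined in Section \ref{sec:appendix}.

\begin{lem}\label{lem:measure}
For an invariant probability measure $\mu$, the limit $\I(\mu)=\lim_{T\to\infty}T^{-1}\int r_T\,d\mu$ exists. It is affine in $\mu$ and continuous in $(H,\mu)$. For every $x\in\Sigma$, each number in $\I(x)$ equals $\I(\mu)$ for some $\mu$. For a closed characteristic $y$, we have $\I(y)=\{\I(\mu_y)\}$.
\end{lem}

\begin{proof}
By \eqref{eq:additive}, the limit exists and $|\I(\mu)-S^{-1}\int r_S\,d\mu|\le C/S$ for all $S>0$. So $\I$ is a uniform limit of continuous affine functions.

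Let $\mu_{x,T}$ be the time average along the orbit of $x$ over $[0,T]$. Cut $[0,T]$ into intervals of length $S$, apply \eqref{eq:additive}, and average over the position of the first cut. This gives
\[
\varlimsup_{T\to\infty}\Big|\frac{r_T(x)}T-\frac1S\int r_S\,d\mu_{x,T}\Big|\le\frac CS .
\]
The function $r_T(x)/T$ is continuous in $T$. So by \eqref{eq:compare}, each $\alpha\in\I(x)$ is its limit along some sequence $T_j\to\infty$. Any limit point $\mu$ of $\mu_{x,T_j}$ is invariant and has $\I(\mu)=\alpha$. For a closed characteristic $y$, the only such limit point is $\mu_y$.
\end{proof}

\begin{lem}\label{lem:hyp}
Let $x$ be a closed characteristic of $H$. Then there are $H_i\to H$ with hyperbolic closed characteristics whose measures converge to $\mu_x$.
\end{lem}

\begin{proof}
By \eqref{eq:realize} and Lemma \ref{lem:franks}, every small change of the monodromy can be realized. So we may first make $x$ non-degenerate and then make $H$ smooth. Keeping $H$ smooth, we may further assume that the monodromy $M$ is semisimple and that its eigenvalues on $\U$ are roots of unity other than $1$. If there are none, we are done.

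Otherwise let $q$ be the order of $M$ on the corresponding spectral subspace. Choose $v$ in this subspace with minimal period $q$. Let $y_s$ be the radial projection to $\Sigma$ of $x(t)+s\Phi^tv$, $t\in\R/q\tau\Z$. As $s\to0$ the projection changes the curve by $O(s^2)$ in every $C^l$ norm. So $y_s$ is embedded, with a tubular neighborhood of radius $as$ for some fixed $a>0$. Also
\[
w:=-J\dot y_s-H'(y_s)=O(s^2)\ \text{ in }C^2,\qquad \langle w,\dot y_s\rangle=0 .
\]
Let $\chi$ be a smooth function on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,a)$. Define
\[
g(y_s(t)+z)=\chi(|z|/s)\langle w(t),z\rangle,\qquad z\perp\dot y_s(t).
\]
Then $\|g\|_{C^2}=O(s)$, and $g=0$, $g'=w$ along $y_s$. So $y_s$ is a closed characteristic of $H_g$, with bounded period. Its measure tends to $\mu_x$ and its monodromy tends to $M^q$.

The matrix $M^q$ is the direct sum of an identity and a hyperbolic matrix, so it is a limit of hyperbolic matrices. One more use of \eqref{eq:realize} and Lemma \ref{lem:franks} makes $y_s$ hyperbolic.
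\end{proof}

\begin{lem}\label{lem:generic}
For a residual set of $H\in\St$, every invariant probability measure is the limit of the measures of an admissible sequence.
\end{lem}

\begin{proof}
We use repeatedly that the boundary of an open set is nowhere dense. Fix a countable base $\{\mathcal V_j\}$ for the space of probability measures on $S^{2n-1}$.

Let $\mathcal A_j$ be the open set of $H$ having a hyperbolic closed characteristic with measure in $\mathcal V_j$. If $H$ has an ergodic measure in $\mathcal V_j$, then $H\in\overline{\mathcal A_j}$ by Theorem \ref{thm:connect}(iii) and Lemma \ref{lem:hyp}. So for $H\notin\bigcup_j\partial\mathcal A_j$, each ergodic measure is a limit of measures on hyperbolic closed characteristics of $H$.

Transitivity is a $G_\delta$ condition, and so is the density of the hyperbolic closed characteristics in $\Sigma$. Both are generic by Theorem \ref{thm:connect}(i).

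The space of triples $(H,x_1,x_2)$, with $x_1,x_2$ hyperbolic closed characteristics, is covered by countably many continuations over open subsets of $\St$. On each of them, the existence of a transverse intersection of $W^u(x_1)$ with $W^s(x_2)$ is an open condition. It is dense by Theorem \ref{thm:connect}(i) and (ii). So generically any two hyperbolic closed characteristics are homoclinically related.

Let $H$ have all these properties. An invariant measure is a limit of finite convex combinations of ergodic measures, hence of measures on hyperbolic closed characteristics. Add, with small weights, finitely many such orbits whose union is nearly dense. Theorem \ref{thm:homoclinic}(ii) then gives the sequence.
\end{proof}

{\bf Proof of Theorem \ref{thm:index}.}
\begin{proof}
Step 1. Let $\mathcal B_{j,l,k}$ be the open set of $H$ having a closed characteristic of type $k$, with measure in $\mathcal V_j$, at Hausdorff distance less than $1/l$ from $\Sigma$. Remove the boundaries of all these sets from the residual set of Lemma \ref{lem:generic}. Let $H$ lie in what remains, and let $\mu\in\mathcal V_j$ be invariant. By Theorem \ref{thm:perturb}, $H$ lies in the closure of $\mathcal B_{j,l,k(H)}$, and hence in the set itself. This proves (i) with $k=k(H)\le\kappa(n)$.

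Step 2. Let $[a,b]$ be the range of $\mu\mapsto\I(\mu)$. Lemma \ref{lem:measure} gives $\I(\Sigma)\subset[a,b]$. By (i), the mean indices of the closed characteristics of type $k$ are dense in $[a,b]$. For $\alpha\in\{a,b\}$ and $l\ge1$, consider the open set
\[
\{x\in\Sigma\mid |r_T(x)/T-\alpha|<1/l\ \text{ for some }T>l\}.
\]
It contains every closed characteristic whose mean index differs from $\alpha$ by less than $1/l$. So it is dense by (i). On the intersection of these sets we have $\I(x)=[a,b]$. Hence $\I(\Sigma)=[a,b]$, and (iii) holds.

Step 3. It remains to arrange $a<b$. By Lemma \ref{lem:measure}, the set of $H$ having two non-degenerate closed characteristics with different mean indices is open. We show that it is dense.

For $H$ as in Step 1, take two distinct closed characteristics of type $k$, and suppose their mean indices agree. Since $k\le n-2$, the first has a pair of simple multipliers on $\U$. By \eqref{eq:realize} and Lemma \ref{lem:franks}, we can rotate this pair slightly without changing the period, the other multipliers, or the second orbit. By \eqref{eq:krein}, the first mean index changes. So the set is dense. Its intersection with the residual set of Step 1 is the required $\mathcal R$.
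\end{proof}

\section{Appendix}\label{sec:appendix}

{\bf The Maslov-type index.} We refer to \cite{Lon02,HW20}. For a Lagrangian subspace $L=A\R^n$ with $A\in U(n)$, put $\det^2L=(\det A)^2$. Let $r_T(x,L)$ be the increment of $\frac1{2\pi}\arg\det^2(\Phi^t_xL)$ over $[0,T]$, and put $r_T(x)=r_T(x,\R^n)$. This is continuous in $(H,x,T)$. The comparison of Maslov indices with different boundary conditions gives
\begin{equation}\label{eq:compare}
|r_T(x,L)-i_1(\Phi_x,[0,T])|\le C
\end{equation}
for all $L$, with $C$ depending only on $n$. After enlarging $C$, it follows that
\begin{equation}\label{eq:additive}
|r_{T+S}(x)-r_T(x)-r_S(\phi^Tx)|\le C.
\end{equation}
Let $y$ be a closed characteristic of type $k$ and period $\tau$. Let $\zeta_j$ be the Krein-positive eigenvalues of its monodromy on $\U$. Then
\begin{equation}\label{eq:krein}
e^{\sqrt{-1}\,\pi\tau\I(\mu_y)}=\pm\prod_j\zeta_j .
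\end{equation}

{\bf Vector fields on spheres.} Let $\nu_p$ denote the $p$-adic valuation.

\begin{thm}[\cite{Ada62,AT60,AW65}]\label{thm:spheres}\leavevmode
\begin{itemize}
\item[(i)] If $\nu_2(N)=4a+b$ with $0\le b\le3$, the largest number of independent vector fields on $S^{N-1}$ is $8a+2^b-1$.
\item[(ii)] For $2\le k\le n$, the bundle $(\C x)^\perp$ over $S^{2n-1}$ has $k-1$ complex independent sections if and only if $M_k\mid n$. Here $\nu_p(M_k)=0$ for primes $p>k$, and
\[
\nu_p(M_k)=\max\{r+\nu_p(r)\mid 1\le r\le (k-1)/(p-1)\}\qquad\text{for }p\le k .
\]
\end{itemize}
\end{thm}

In particular $M_2=2$, $M_3=24$ and $2^{k-1}\mid M_k$. This gives \eqref{eq:kappa}.

\medskip
{\bf Homoclinic orbits.} Two hyperbolic closed orbits are \emph{homoclinically related} if the unstable manifold of each has a transverse intersection, in $\Sigma$, with the stable manifold of the other. The \emph{homoclinic class} of an orbit is the closure of the union of the orbits related to it. The next statement follows from the Birkhoff--Smale theorem and the shadowing lemma; see \cite{FH19}.

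\begin{thm}\label{thm:homoclinic}\leavevmode
\begin{itemize}
\item[(i)] Let $x$ be a hyperbolic closed characteristic with a transverse homoclinic orbit. For all large $j$ there is a closed characteristic which, in one minimal period, follows the homoclinic orbit once and makes $j$ turns near $x$. The time per period that it spends outside a given neighborhood of $x$ lies in an interval whose length is bounded in $j$.
\item[(ii)] Let $x_1,\dots,x_l$, $l\ge2$, be distinct and homoclinically related. Each convex combination of their measures is a limit of measures on hyperbolic closed characteristics which have transverse homoclinic orbits and pass arbitrarily close to every point of $x_1,\dots,x_l$.
\end{itemize}
\end{thm}

{\bf Closing and connecting lemmas.} The following results are stated in the literature for $C^2$ perturbations of a Hamiltonian near a compact regular level. A nearby level of a nearby Hamiltonian is again star-shaped, and its flow is a time change of \eqref{eq:system} for a nearby element of $\St$. So they take the form below.

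\begin{thm}\label{thm:connect}\leavevmode
\begin{itemize}
\item[(i)] {\rm(Bessa, Ferreira, Rocha and Varandas \cite{BFRV17}.)} For a dense set of $H\in\St$, the flow is transitive and $\Sigma$ is a homoclinic class.
\item[(ii)] {\rm(Hayashi's connecting lemma \cite{Hay97}; for the conservative and Hamiltonian settings see \cite{WX00,BFRV17}.)} Suppose the flow is transitive and $x_1,x_2$ are hyperbolic closed characteristics. After an arbitrarily small change of $H$, the unstable manifold of the continuation of $x_1$ has a transverse intersection with the stable manifold of the continuation of $x_2$.
\item[(iii)] {\rm(Ma\~n\'e's ergodic closing lemma \cite{Man82}; see Arnaud \cite{Arn98} for the conservative versions.)} If $\mu$ is ergodic, there are $H_i\to H$ with closed characteristics whose measures converge to $\mu$.
\end{itemize}
\end{thm}

Parts (ii) and (iii) are used only for Theorem \ref{thm:index}.

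\end{document}
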